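\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\title{Rank 1 isometries and bounded cohomology with Banach coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\G{{\Gamma}}
\def\B{{\mathcal B}}
\def\e{{\epsilon}}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a group, not virtually cyclic, with a WPD rank 1 isometry of
a $CAT(0)$ space, or any other acylindrically hyperbolic group. Suppose
that $\G$ has no nontrivial finite normal subgroup and acts by linear
isometries on a Banach space $V\neq 0$ that does not contain $\ell^1$.
We prove that $H^n_b(\G;V^*)\to H^n(\G;V^*)$ has infinite-dimensional
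kernel for every $n\geq 2$. This includes all unitary, all reflexive and
all separable dual coefficient modules, and the condition on $V$ is
optimal. As a consequence, any one nonzero reflexive module detects
whether an irreducible nonpositively curved manifold of finite volume is
locally symmetric of higher rank.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

A {\it Banach $\G$-module} is a real Banach space $E$ with an action of
the group $\G$ by linear isometries. Its dual $E^*$ always carries the
dual action. We write
$$EH^n_b(\G;E)=Ker\big(H^n_b(\G;E)\to H^n(\G;E)\big)$$
for the exact bounded cohomology, with the seminorm induced by the sup
norm on cochains. Thus $EH^2_b(\G;\R)$ is the space
$\widetilde{QH}(\G)$ of quasi-homomorphisms modulo homomorphisms and
bounded functions.

Bestvina and Fujiwara \cite{BF} proved that $EH^2_b(\G;\R)$ is
infinite-dimensional if $\G$ is not virtually cyclic and has a WPD action
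on a $CAT(0)$ space with a rank 1 element. Such groups are now known to
be acylindrically hyperbolic \cite[Theorem H]{BBF1}, \cite{Os}, and the
theorem has been extended in two directions.

The first concerns the coefficients. In degree 2, the modules
$\ell^p(\G)$ were treated by Hamenst\"adt \cite{Ha} and Hull-Osin
\cite{HO}, and finite-dimensional modules over free groups by Rolli
\cite{Rol}. Bestvina, Bromberg and Fujiwara \cite{BBF2} showed that
$EH^2_b(\G;E)$ is infinite-dimensional whenever $\G$ is acylindrically
hyperbolic, $E$ is uniformly convex, and the maximal finite normal
subgroup of $\G$ fixes a nonzero vector. They suggest that uniform
convexity is close to being necessary.

The second concerns the degree. For real coefficients, degree 3 is due
to Frigerio-Pozzetti-Sisto \cite{FPS}, building on Soma \cite{So}. Very
recently Monod and Zhou \cite{MZ} proved that $H^n_b(F;\R)$ is
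infinite-dimensional for nonabelian free groups $F$ and all $n\geq 2$,
and by \cite{DGO,FPS} this passes to acylindrically hyperbolic groups.
Their classes are pulled back from quotients of $F$. The method allows
dual modules that factor through the quotient, but it does not apply to
a prescribed faithful representation.

We treat all degrees at once, for a class of coefficients much larger
than the uniformly convex ones.

\begin{main}
Let $\G$ be an acylindrically hyperbolic group, for example a group that
is not virtually cyclic and has a WPD action on a $CAT(0)$ space with a
rank 1 element. Let $K$ be its maximal finite normal subgroup. Let $V$
be a Banach $\G$-module with $V^K\neq 0$ and with no subspace isomorphic
to $\ell^1$. Then $EH^n_b(\G;V^*)$ is infinite-dimensional for every
$n\geq 2$. In fact, it admits a bounded linear map onto
$\ell^\infty/c_0$.
\end{main}

In particular, the dimension is at least the continuum even modulo the
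classes of seminorm zero. Every reflexive module, and every separable
dual module, is the dual of a module without $\ell^1$. To our knowledge
the theorem is new for general unitary representations of $F_2$ when
$n\geq 3$, and for general reflexive ones when $n=2$. The proof does not
use \cite{MZ} or hyperbolic manifolds. The assumption on $K$ is
necessary, since $H^n_b(\G;E)\cong H^n_b(\G/K;E^K)$; see
\cite[Section 8.5]{Mo}.

The argument only looks at one orbit. A subset of a Banach space is {\it
weakly precompact} if every sequence in it has a weakly Cauchy
subsequence. By Rosenthal's theorem \cite{Ro}, all bounded sets have this
property if and only if the space does not contain $\ell^1$.

\begin{thm}\label{general}
Let $\G$ and $K$ be as in the Main Theorem and let $E$ be a Banach
$\G$-module. Assume one of the following.
\begin{enumerate}[(1)]
\item Some $\lambda\in E^*$ that does not vanish on $E^K$ has weakly
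precompact orbit.
\item $E=L^1(\mu)$ for a $\sigma$-finite measure $\mu$, and $E^K\neq 0$.
\end{enumerate}
Then for every $n\geq 2$ there is a bounded linear map from
$EH^n_b(\G;E)$ onto $\ell^\infty/c_0$.
\end{thm}

So, provided $E^K\neq 0$, all isometric representations on $L^p$ spaces
with $1\leq p<\infty$ are covered. Condition (1) is inherited by any
module $E$ with $E^K\ne0$ that has a bounded equivariant injection into
a reflexive module. An example is the space
$\ell^1_0(\G)\subset\ell^2(\G)$ of summable functions with sum zero,
which is listed as an open case in \cite{BBF2}. (We do not treat the
other open case listed there, the bounded operators on $\ell^2(\G)$.)

Recall that $H^n_b(\G;\ell^\infty(\G))=0$ for $n\geq 1$. Hence, already
for $\G=F_2$, the Main Theorem fails for every larger class of Banach
spaces $V$ that is closed under isomorphisms and subspaces. It also
cannot be extended to all separable modules, since
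$H^2_b(F_2;c_0(F_2))=0$ by work of Ozawa (see \cite{BBF2}). One might
still hope that it is enough for $V^*$ not to contain $\ell^\infty$. This
is false too, and for separable spaces $\ell^1$ remains the exact
dividing line when subspaces are replaced by quotients.

\begin{thm}\label{vanishing}
Let $\G$ be a countable group and $B$ a separable Banach space that
contains $\ell^1$. There is a Banach $\G$-module $V\neq 0$, isomorphic as
a Banach space to a quotient of $B$, such that $H^n_b(\G;V^*)=0$ for all
$n\geq 2$. Moreover, $V^*$ is isomorphic to a subspace of an $L^1$ space,
so it contains neither $c_0$ nor $\ell^\infty$.
\end{thm}

As an application of the Main Theorem, in the irreducible case the
characterization of higher rank symmetric spaces from \cite{BF} holds
with $\R$ replaced by any reflexive module.

\begin{thm}\label{symmetric}
Let $M$ be a complete nonpositively curved Riemannian manifold of finite
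volume. Suppose that $\tilde M$ is de Rham irreducible and that
$\G=\pi_1(M)$ is not virtually cyclic. Fix a reflexive Banach $\G$-module
$E\neq 0$. If $\tilde M$ is a symmetric space of rank $>1$ then
$EH^2_b(\G;E)=0$. If it is not, then $EH^n_b(\G;E)$ is
infinite-dimensional for all $n\geq 2$.
\end{thm}

\begin{proof}
If $\tilde M$ is not a symmetric space of rank $>1$, the Rank Rigidity
Theorem (\cite{Ba,Eb}, in the form stated in \cite[Section 1]{BF}) says
that $\G$ contains a rank 1 isometry. The deck action is proper and $\G$
is torsion-free, so the Main Theorem applies with $V=E^*$.

The other half is a combination of known results. Restriction to a
subgroup of finite index is injective, so we may assume that $\G$ is a
lattice in a connected center-free simple Lie group of rank $>1$. A
cochain on $\G$ takes values in a separable submodule, so we may assume
that $E$ is separable. By reflexivity, $E=E^\G\oplus E_0$ as a module
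\cite{BRS}. Monod and Shalom \cite[Theorem 1.4]{MS} proved that $H^2_b$
of such a lattice vanishes for every separable dual module without
nonzero invariant vectors, in particular for $E_0$. Finally, a
quasi-homomorphism $\G\to E^\G$ is at bounded distance from a homogeneous
one. The composition of the latter with any functional is a homomorphism,
because $\widetilde{QH}(\G)=0$ \cite{BM1,BM2}. So it is itself a
homomorphism.
\end{proof}

Our cocycles are higher-dimensional relatives of the counting
quasi-homomorphisms of Brooks \cite{Br} and of their vector-valued
versions in \cite{BBF2}. After fixing notation in Section
\ref{s:cochains}, we build in Section \ref{s:systems} finite families of
intervals of integers, each carrying a cocycle and a chain. This is the
heart of the proof, and no group appears in it. In Section \ref{s:free}
we copy the intervals into the Cayley tree of a free group. The resulting
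bounded cocycles are detected by chains with small boundary that are
spread along a random word. Section \ref{s:dimension} completes the proofs
of Theorem \ref{general} and the Main Theorem, and Section
\ref{s:vanishing} proves Theorem \ref{vanishing}.

\section{Chains and cochains}\label{s:cochains}

All chains and cochains are alternating. A {\it $k$-chain} on a set $Y$
is an element of $C_k(Y)=\Lambda^{k+1}\R[Y]$, and a {\it $k$-simplex} is
a product $y_0\wedge\cdots\wedge y_k$ of distinct points. We include
$C_{-1}(Y)=\R$, spanned by the empty simplex $1$. The boundary operator
is given by $\partial y=1$ and
$$\partial(y\wedge z)=z-y\wedge\partial z.$$
For a Banach space $Z$ we put on $C_k(Y)\otimes Z$ the norm
$$\Big|\sum_\sigma\sigma\otimes f_\sigma\Big|=\sum_\sigma\|f_\sigma\|,$$
where each simplex appears with one orientation. A $k$-cochain is a
linear map on $C_k(Y)$, and $\delta\phi=\phi\circ\partial$. Any map of
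sets pushes chains forward and pulls cocycles back to cocycles.

The bounded equivariant $E$-valued cochains on the set $\G$ compute
$H^*_b(\G;E)$ together with its seminorm; see \cite{FPS}.

\begin{lemma}[Cones]\label{cone}
Let $\alpha$ be a $k$-cocycle on $Y$, $k\geq 0$, and let $*\notin Y$.
Define a $(k+1)$-cochain $\hat\alpha$ on $Y\cup\{*\}$ that vanishes on
simplices in $Y$ and satisfies $\hat\alpha(*\wedge\sigma)=\alpha(\sigma)$
for $\sigma$ in $Y$. Then $\hat\alpha$ is a cocycle.
\end{lemma}

\begin{proof}
Clearly $\delta\hat\alpha$ vanishes on simplices in $Y$. If $\tau$ is a
$(k+1)$-simplex in $Y$ then
$\delta\hat\alpha(*\wedge\tau)=\hat\alpha(\tau-*\wedge\partial\tau)
=-\alpha(\partial\tau)=0$.
\end{proof}

\section{Interval systems}\label{s:systems}

Let $\N=\{1,2,\dots\}$. Throughout this section we fix $\eta>0$ and a
sequence $(f_m)_{m\in\N}$ in a Banach space $Z$ with two properties.
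\begin{enumerate}
\item[{\bf (W)}] $f_m\to 0$ weakly.
\item[{\bf (U)}] The norm of a finite sum $\sum t_mf_m$ does not depend on
the signs of the coefficients $t_m$.
\end{enumerate}

An {\it interval} of a finite set $S\subset\N$ is a nonempty set of the
form $S\cap[a,b]$.

\begin{definition}
Let $k\geq 0$. A {\it $k$-system} on $S$ is a nonempty family of
intervals of $S$, no two with the same minimum and no two with the same
maximum. Each interval $I$ of the family is equipped with a real
$k$-cocycle $\alpha_I$ on $I$, a $k$-chain $z_I$ on $I$ and a weight
$w_I>0$, subject to the following axioms.
\begin{enumerate}
\item[{\bf (S1)}] $\alpha_I(z_I)=1$ and $|z_I|\leq 1$.
\item[{\bf (S2)}] For every $k$-simplex $\sigma$ in $S$ we have
$\sum_{I\supset\sigma}|\alpha_I(\sigma)|\leq (k+1)!$.
\item[{\bf (S3)}] $\big|\sum_I w_I\,\partial z_I\otimes f_{\min I}\big|
\leq\eta\sum_I w_I$.
\end{enumerate}
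\end{definition}

The point is that the bound in (S2) does not depend on $\eta$. We will
construct systems by induction on $k$. Since (W) comes with no rate, we
cannot fix the size of $S$ beforehand. Instead we read the elements of an
infinite set one at a time and build the system as we go. To express this
we use fronts, a notion from the theory of Nash-Williams \cite{NW}.

\begin{definition}
A {\it front} is a collection $\B$ of nonempty finite subsets of $\N$
such that every infinite subset of $\N$ has exactly one initial segment
in $\B$. A choice of a $k$-system on each $S\in\B$ is {\it coherent} if
the following holds. Suppose $S_1,S_2\in\B$, $I$ belongs to the system on
$S_1$, and $S_1\cap[1,\max I]=S_2\cap[1,\max I]$. Then $I$ belongs to the
system on $S_2$, with the same $\alpha_I$ and the same $z_I$.
\end{definition}

Note that the weights are not required to agree.

\begin{prop}\label{systems}
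For every $k\geq 0$ there is a front with a coherent choice of
$k$-systems.
\end{prop}

The proof occupies the rest of the section. For $k=0$, call a finite set
$S$ large if the convex hull of $\{f_m: m\in S\}$ contains a vector of
norm $<\eta$. Let $\B$ consist of the large sets with no large proper
initial segment. By (W) and Mazur's theorem, $\B$ is a front. On
$S\in\B$ take all singletons $I=\{m\}$, with $z_I=m$ and $\alpha_I(m)=1$.
For the weights take the coefficients of a convex combination of norm
$<\eta$, perturbed so that they are all positive. The axioms and
coherence are immediate.

From now on we assume that $\B$ is a front with a coherent choice of
$k$-systems, and we construct a front $\B'$ with a coherent choice of
$(k+1)$-systems. We gain a dimension by passing from vertices of a binary
tree to their common ancestors. This device is borrowed from the
Erd\H os-Hajnal stepping-up lemma in Ramsey theory (see \cite{GRS}).

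\subsection{The tree}

Let $N\subset\N$ be infinite. We grow a rooted binary tree depth first,
and use the elements of $N$ as labels. To {\it visit} a vertex $u$ means
to do the following.
\begin{enumerate}[(1)]
\item Give $u$ the least unused element of $N$ as its {\it entry label}
$i(u)$.
\item Let $S_u$ be the set of entry labels of the proper ancestors of
$u$. If $S_u\in\B$, declare $u$ a leaf. Otherwise create two children
$u^+,u^-$, visit $u^+$, and then visit $u^-$.
\item Give $u$ the least unused element of $N$ as its {\it exit label}
$o(u)$.
\end{enumerate}

\begin{lemma}[Termination]\label{termination}
The visit to the root ends after using a finite initial segment $S'$ of
$N$. As $N$ varies, these sets $S'$ form a front $\B'$.
\end{lemma}

\begin{proof}
If the visit to a vertex begins and never ends, the same is true for one
of its children. So if the visit to the root does not end, there is an
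infinite branch. The entry labels increase along this branch, and no
initial segment of the set they form is in $\B$. This is impossible as
$\B$ is a front.

The procedure never looks at an element of $N$ that it does not use.
Hence every infinite set with initial segment $S'$ produces the same
labelled tree. In particular, an infinite set has only one initial
segment in $\B'$.
\end{proof}

Fix $S'\in\B'$ and its tree $T$. Let $T_u$ be the subtree consisting of
$u$ and its descendants, and let $\nu:S'\to T$ send each label to the
vertex that carries it. The labels of the vertices of $T_u$ form the
interval
$$I'_u=S'\cap[i(u),o(u)].$$
When a vertex appears in a simplex or is regarded as an integer, it
stands for its entry label. The letter $l$ will always denote a leaf.

For each leaf $l$ we have $S_l\in\B$, so the set of proper ancestors of
$l$ carries a $k$-system. A vertex $q$ that is not a leaf is {\it
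closing} if it is the maximum of an interval of the system on $S_l$ for
some $l\in T_q$. By coherence this then holds for all $l\in T_q$, and the
interval, its cocycle and its chain do not depend on $l$. Call them
$I_q,\alpha_q,z_q$, and denote the weight of $I_q$ in the system on $S_l$
by $w_q^l$. The interval $I_q$ is the path in $T$ from a vertex $s(q)$
down to $q$. We record two facts.
\begin{itemize}
\item The intervals of the system on $S_l$ are exactly the $I_q$, for
$q$ a closing ancestor of $l$.
\item If $q\neq q'$ and $s(q)=s(q')$, then neither of $q,q'$ is an
ancestor of the other. Otherwise one system would have two intervals with
the same minimum.
\end{itemize}

Call $u$ {\it active} if $u=s(q)$ for some closing $q$. The intervals of
the new system on $S'$ are the $I'_u$ with $u$ active. There is at least
one, and they have distinct minima and distinct maxima.

\subsection{The cocycles}

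Let $q$ be closing, $u=s(q)$, and let $c$ be a child of $q$. Define
$d_c:I'_u\to I_q\cup\{*\}$ as follows. If $\nu(m)\in T_c$ then
$d_c(m)=*$. Otherwise $d_c(m)$ is the last common ancestor of $c$ and
$\nu(m)$, which lies on the path from $u$ to $q$. By Lemma \ref{cone},
the pullback $\beta_c$ of $\hat\alpha_q$ by $d_c$ is a $(k+1)$-cocycle on
$I'_u$. For active $u$ put
$$\alpha'_u=\sum_{q:\,s(q)=u}(\beta_{q^+}-\beta_{q^-}).$$

\begin{lemma}\label{overlap}
The cocycles $\alpha'_u$ satisfy (S2).
\end{lemma}

\begin{proof}
Let $\sigma=m_0\wedge\cdots\wedge m_{k+1}$. Suppose that $c$ is a child of
a closing vertex $q$ and that $\beta_c(\sigma)$ is defined and nonzero.
Then $\nu(m_j)\in T_c$ for exactly one $j$. We fix $j$ and bound the sum
of these $|\beta_c(\sigma)|$.

For $t\neq j$, the vertex $d_c(m_t)$ is the last common ancestor of
$\nu(m_j)$ and $\nu(m_t)$. So these vertices span a $k$-simplex
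$\sigma_j\subset I_q$ that does not depend on $c$, and
$|\beta_c(\sigma)|=|\alpha_q(\sigma_j)|$. Choose a leaf
$l\in T_{\nu(m_j)}$. Every $q$ that occurs is an ancestor of $l$, and it
determines $c$. By (S2) for $S_l$, the sum is at most $(k+1)!$. There are
$k+2$ values of $j$.
\end{proof}

\subsection{The chains}

\begin{lemma}[Balancing]\label{balancing}
There is a positive function $p$ on the leaves of $T$ such that for every
closing $q$
$$\sum_{l\in T_{q^+}}p(l)w_q^l=\sum_{l\in T_{q^-}}p(l)w_q^l.$$
It can be chosen so that for every $u$ its restriction to $T_u$ is
determined, up to a positive factor, by $S_u$ and the labelled tree
$T_u$.
\end{lemma}

\begin{proof}
We define a probability measure $p_u$ of full support on the leaves of
$T_u$, working from the leaves to the root. For a leaf there is no choice.
Otherwise let $p_u=tp_{u^+}+(1-t)p_{u^-}$. Here $t=\frac12$ if $u$ is not
closing. If $u$ is closing, $t\in(0,1)$ is the unique solution of
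$$t\sum_l p_{u^+}(l)w_u^l=(1-t)\sum_l p_{u^-}(l)w_u^l.$$
Let $p$ be the measure obtained at the root. Its restriction to $T_u$ is
a positive multiple of $p_u$.
\end{proof}

For $l\in T_{q^\pm}$ write $h_q(l)=\pm1$. For active $u$ put
\begin{align*}
w'_u&=\sum_{q:\,s(q)=u}\ \sum_{l\in T_q}p(l)w_q^l,\\
z'_u&=\frac1{w'_u}\sum_{q:\,s(q)=u}\ \sum_{l\in T_q}
p(l)w_q^l\,h_q(l)\ l\wedge z_q.
\end{align*}

\begin{proof}[Proof of Proposition \ref{systems}]
In view of Lemma \ref{overlap}, it remains to check (S1), (S3) and
coherence for the data $(I'_u,\alpha'_u,z'_u,w'_u)$.

{\bf (S1).} The chain $z'_u$ is a convex combination of chains on $I'_u$
of norm $\leq 1$. Let $s(q)=u$ and $l\in T_q$, and let $c$ be the child of
$q$ with $l\in T_c$. The map $d_c$ sends $l$ to $*$ and fixes $I_q$, so
$\beta_c(l\wedge z_q)=\alpha_q(z_q)=1$. If $\beta_{c'}$ is any other term
in the definition of $\alpha'_u$, then $c'$ is neither $l$ nor an
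ancestor of $l$, by the second fact recorded above. So $T_{c'}$ contains
no vertex of $l\wedge z_q$, and $\beta_{c'}(l\wedge z_q)=0$. Therefore
$\alpha'_u(l\wedge z_q)=h_q(l)$, which gives $\alpha'_u(z'_u)=1$.

{\bf (S3).} We have $\partial(l\wedge z_q)=z_q-l\wedge\partial z_q$. By
Lemma \ref{balancing} the terms $z_q$ cancel in $\partial z'_u$. Since
$\min I'_{s(q)}=\min I_q$, we obtain
$$\sum_u w'_u\,\partial z'_u\otimes f_{\min I'_u}=
-\sum_l p(l)\ l\wedge\Big(\sum_q h_q(l)\,w_q^l\,\partial z_q\otimes
f_{\min I_q}\Big),$$
where $q$ runs over the closing ancestors of $l$. For fixed $l$ the
indices $\min I_q$ are distinct. So by (U) the signs $h_q(l)$ do not
affect the norm of the inner sum, and (S3) for $S_l$ applies to it. The
norm of the right-hand side is therefore at most
$$\eta\sum_lp(l)\sum_qw_q^l=\eta\sum_uw'_u.$$

{\bf Coherence.} Suppose that another member of $\B'$ agrees with $S'$ on
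$[1,o(u)]$. The two runs of the procedure are then identical until the
visit to $u$ ends. So they produce the same set $S_u$ and the same
labelled tree $T_u$. These data determine the systems on $S_l$ for all
$l\in T_u$. Hence they determine whether $u$ is active, the interval
$I'_u$, the cocycle $\alpha'_u$ and, by Lemma \ref{balancing}, the chain
$z'_u$.
\end{proof}

\section{Bounded cocycles on the free group}\label{s:free}

Let $F$ be the free group on $x_+,x_-,y$. Let $\Omega=\{\pm1\}^\N$ with
the uniform product measure. For $\e\in\Omega$ put $g_0(\e)=1$ and
$$g_m(\e)=x_{\e_1}\,y\,x_{\e_2}\,y^2\cdots y^{m-1}x_{\e_m}\qquad(m\geq1).$$
These points lie in order on a ray in the Cayley tree of $F$. We often
omit $\e$ from the notation.

\begin{definition}\label{admissible}
A Banach $F$-module $E$ is {\it admissible} if there are sequences
$v_m\in E$ and $\lambda_m\in E^*$ and a constant $D$ such that
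\begin{itemize}
\item $\|v_m\|\leq D$, $\|\lambda_m\|\leq 1$ and
$\langle\lambda_m,v_m\rangle=1$ for all $m\in\N$, and
\item for every $\e\in\Omega$ the set $\{g_m(\e)\lambda_m:m\in\N\}$ is
weakly precompact in $E^*$.
\end{itemize}
\end{definition}

For the rest of the section we fix an admissible module $E$ and $n\geq2$,
and we set $k=n-2$.

\subsection{A weakly null sequence}

Let $W\subset E^*$ be the closed span of the $F$-orbits of the
$\lambda_m$. It is separable. Define simple functions
$f_m\in Z=L^1(\Omega\times\Omega;W)$ by
$$f_m(\e,r)=r_m\,g_m(\e)\lambda_m.$$
The next lemma is a simple instance of known results on weak
precompactness in Bochner spaces (see Bourgain \cite{Bo}). We include a
proof.

\begin{lemma}\label{null}
The sequence $(f_m)$ satisfies (W) and (U).
\end{lemma}

\begin{proof}
Changing the sign of a coordinate $r_m$ preserves the measure, and this
gives (U). Every functional on $Z$ is integration against a bounded
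weak-$*$ Borel function $\Phi:\Omega\times\Omega\to W^*$ (see
\cite[Section 1.5]{CM}). By dominated convergence, (W) follows if we show
that for each fixed $\e$
$$\int_\Omega r_m\,\langle\Phi(\e,r),g_m(\e)\lambda_m\rangle\,dr\to0.$$
Any subsequence has a further subsequence along which $g_m(\e)\lambda_m$
is weakly Cauchy. Along it, the uniformly bounded functions
$r\mapsto\langle\Phi(\e,r),g_m(\e)\lambda_m\rangle$ converge pointwise,
and hence in $L^2(\Omega)$. The coordinates $r_m$ are orthonormal, so the
integrals tend to 0 along this subsequence.
\end{proof}

We now apply Proposition \ref{systems} to this sequence, with
$\eta=1,\frac12,\frac13,\dots$ in turn. At the $i$th step we take an
initial segment $S_i$ of $\N-(S_1\cup\cdots\cup S_{i-1})$ that carries a
$k$-system $\mathcal I_i$ with $\eta=1/i$. The sets $S_i$ are disjoint,
and every $I\in\mathcal I_i$ is a set $[a,b]$ of consecutive integers.
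Rescale the weights so that $\sum_{I\in\mathcal I_i}w_I=1$.

\begin{lemma}\label{signs}
There are signs $\theta_I=\pm1$ such that for every $i$
$$\int_\Omega\Big|\sum_{I=[a,b]\in\mathcal I_i}
\theta_I\,w_I\,\e_a\e_{b+1}\ \partial z_I\otimes g_a\lambda_a\Big|\,d\e
\leq\frac1i.$$
\end{lemma}

\begin{proof}
Fix $i$ and choose the signs $\theta_I$, $I\in\mathcal I_i$,
independently and uniformly. The minima $a$ are distinct, so for fixed
$\e$ the family $(\theta_I\e_a\e_{b+1})_I$ has the same distribution as
$(r_a)_I$. The average of the left-hand side is thus
$|\sum_Iw_I\,\partial z_I\otimes f_{\min I}|$, which is at most $1/i$ by
(S3).
\end{proof}

\subsection{Construction of cocycles}

Let $I=[a,b]$ belong to one of the systems. A {\it copy} of $I$ is an
oriented segment $J$ in the Cayley tree whose label has the form
$$x_{t_a}\,y^a\,x_{t_{a+1}}\,y^{a+1}\cdots y^b\,x_{t_{b+1}},
\qquad t_a,\dots,t_{b+1}\in\{\pm1\}.$$
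Put $sgn(J)=t_at_{b+1}$, and let $g_J\in F$ be the second vertex of $J$.
Each interior vertex of $J$ lies on a unique maximal subsegment labelled
by a positive power of $y$. We call this subsegment its {\it run}.

Define $\rho_J:F\to I\cup\{*_0,*_1\}$ by first projecting to the nearest
point of $J$, and then sending the initial vertex to $*_0$, the terminal
vertex to $*_1$, and an interior vertex to the length of its run. Two
applications of Lemma \ref{cone} give an $n$-cocycle on
$I\cup\{*_0,*_1\}$ that has the value $\alpha_I(\sigma)$ on
$*_0\wedge*_1\wedge\sigma$ and vanishes on simplices missing $*_0$ or
$*_1$. Let $\alpha_J$ be its pullback by $\rho_J$. For
$\xi=(\xi_i)\in\ell^\infty$ define
$$\phi_\xi=\sum_i\xi_i\sum_{I\in\mathcal I_i}\theta_I
\sum_{J\text{ copy of }I}sgn(J)\ \alpha_J\cdot g_Jv_{\min I}.$$

\begin{lemma}\label{bounded}
On each simplex this sum has finitely many nonzero terms, and $\phi_\xi$
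is an equivariant $E$-valued $n$-cocycle on $F$ with
$\|\phi_\xi\|_\infty\leq(n+1)!\,D\,\|\xi\|_\infty$.
\end{lemma}

\begin{proof}
Let $\tau$ be an $n$-simplex in $F$. If $\alpha_J(\tau)\neq0$, then one
vertex $\gamma$ of $\tau$ projects to the initial vertex of $J$, one
vertex $\gamma'$ projects to the terminal vertex, and the remaining
$k+1\geq1$ vertices project to the interior. Fix the ordered pair
$(\gamma,\gamma')$ and consider all such $J$. They are subsegments of
$[\gamma,\gamma']$, oriented from $\gamma$ to $\gamma'$, so there are
finitely many.

Each remaining vertex has the same projection to $J$ as to
$[\gamma,\gamma']$. The run of this projection is flanked in $J$ by
letters $x_\pm$, so it is also a maximal $y$-segment of
$[\gamma,\gamma']$. Hence these runs, and the $k$-simplex $\sigma$ formed
by their lengths, do not depend on $J$. If $J$ is a copy of $I$ then
$\sigma\subset I$ and $|\alpha_J(\tau)|=|\alpha_I(\sigma)|$. At most one
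copy of each $I$ occurs, because the position of a copy of $I$ in
$[\gamma,\gamma']$ is determined by any one of its runs. Finally,
$\sigma$ lies in at most one $S_i$. By (S2), the sum of
$|\alpha_J(\tau)|$ over these $J$ is at most $(k+1)!=(n-1)!$.

There are $(n+1)n$ pairs $(\gamma,\gamma')$, and the bound follows. Each
$\alpha_J$ is a cocycle, so $\phi_\xi$ is a cocycle. It is equivariant
because $F$ permutes the copies of $I$, with $sgn(hJ)=sgn(J)$,
$g_{hJ}=hg_J$ and $\alpha_{hJ}(h\tau)=\alpha_J(\tau)$.
\end{proof}

\subsection{Detecting the cocycles}

For a chain $z$ on $S_i$ and $\e\in\Omega$, let $g_*z$ be the image of
$z$ under $m\mapsto g_m(\e)$, and put
$$\tilde z=g_0\wedge g_R\wedge g_*z,\qquad R=\max S_i+1.$$
For a bounded equivariant $E$-valued $n$-cochain $\phi$ on $F$ define
$$L_i(\phi)=\sum_{I=[a,b]\in\mathcal I_i}\theta_I\,w_I\int_\Omega
\e_a\e_{b+1}\,\langle g_a\lambda_a,\phi(\tilde z_I)\rangle\,d\e.$$
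The integrands depend on finitely many coordinates. By (S1),
$|L_i(\phi)|\leq\|\phi\|_\infty$.

\begin{lemma}\label{pairing}
$L_i(\phi_\xi)=\xi_i$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a $k$-simplex in $S_i$. A copy $J$ with
$\alpha_J(\tilde\sigma)\neq0$ lies in $[g_0,g_R]$. It has the same
orientation, since both labels are positive words. The segment
$[g_0,g_R]$ contains exactly one copy $J$ of each $I'=[a',b']$ with
$b'<R$, and no other copies. For this copy $sgn(J)=\e_{a'}\e_{b'+1}$,
$g_J=g_{a'}$, $\rho_J(g_0)=*_0$ and $\rho_J(g_R)=*_1$. Moreover,
$\rho_J(g_m)$ is $m$ if $m\in I'$, and is $*_0$ or $*_1$ otherwise. Thus
$$\phi_\xi(\tilde\sigma)=\xi_i
\sum_{\sigma\subset I'=[a',b']\in\mathcal I_i}
\theta_{I'}\,\e_{a'}\e_{b'+1}\,\alpha_{I'}(\sigma)\,g_{a'}v_{a'}.$$
When we substitute this in $L_i$ we meet the integrals
$$\int_\Omega\e_a\e_{b+1}\e_{a'}\e_{b'+1}\,
\langle g_a\lambda_a,g_{a'}v_{a'}\rangle\,d\e$$
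for $I=[a,b]$ and $I'=[a',b']$ in $\mathcal I_i$. If $I\neq I'$ then
$b\neq b'$. The coordinate $\e_{\max(b,b')+1}$ then occurs exactly once
as a factor, and $g_a,g_{a'}$ do not depend on it, so the integral is 0.
If $I=I'$ the integral is 1. Hence
$L_i(\phi_\xi)=\xi_i\sum_Iw_I\alpha_I(z_I)=\xi_i$.
\end{proof}

\begin{lemma}[Small boundary]\label{small}
If $\psi$ is a bounded equivariant $(n-1)$-cochain then
$|L_i(\delta\psi)|\leq\|\psi\|_\infty/i$.
\end{lemma}

\begin{proof}
For $I=[a,b]\in\mathcal I_i$ we have
$$\partial\tilde z_I=g_R\wedge g_*z_I-g_0\wedge g_*z_I
+g_0\wedge g_R\wedge g_*\partial z_I.$$
By equivariance,
$$\langle g_a\lambda_a,\psi(g_R\wedge g_*z_I)\rangle=
\langle\lambda_a,\psi(g_a^{-1}(g_R\wedge g_*z_I))\rangle.$$
The right-hand side involves only the elements $g_a^{-1}g_m$ with
$m\geq a$, so it does not depend on $\e_a$. Its integral against
$\e_a\e_{b+1}$ is therefore 0. Next,
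$\langle g_a\lambda_a,\psi(g_0\wedge g_*z_I)\rangle$ involves only the
$g_m$ with $m\leq b$. It does not depend on $\e_{b+1}$, and its integral
against $\e_a\e_{b+1}$ is also 0.

Only the third term is left. Write the $E^*$-valued chain in Lemma
\ref{signs} as $\sum_\tau\tau\otimes\kappa_\tau(\e)$, where $\tau$ runs
over the $(k-1)$-simplices of $S_i$. Then
$$|L_i(\delta\psi)|=\Big|\int_\Omega\sum_\tau
\langle\kappa_\tau,\psi(\tilde\tau)\rangle\,d\e\Big|
\leq\|\psi\|_\infty\int_\Omega\sum_\tau\|\kappa_\tau\|\,d\e
\leq\frac{\|\psi\|_\infty}i$$
by that lemma.
\end{proof}

\begin{thm}\label{free}
If $E$ is an admissible $F$-module and $n\geq2$, there is a linear map of
norm $\leq1$ from $H^n_b(F;E)$ onto $\ell^\infty/c_0$.
\end{thm}

\begin{proof}
Send the class of $\phi$ to the class of the sequence $(L_i(\phi))_i$.
This is well defined by Lemma \ref{small}, and it is onto by Lemmas
\ref{bounded} and \ref{pairing}.
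\end{proof}

\section{Infinite dimension of $EH^n_b(\G;E)$}\label{s:dimension}

We need one more source of admissible modules.

\begin{lemma}\label{L1}
Let $\mu$ be a probability measure. Then $L^1(\mu)$ is admissible for
every action of $F$ by linear isometries.
\end{lemma}

\begin{proof}
By Lamperti's description of the isometries \cite{La}, $F$ acts by
automorphisms $A\mapsto gA$ on the measure algebra, and the dual action
on $L^\infty(\mu)$ satisfies $|g1_A|=1_{gA}$. For fixed $g$ we have
$\mu(gA)\to0$ as $\mu(A)\to0$. We will take $\lambda_m=1_{A_m}$ and
$v_m=1_{A_m}/\mu(A_m)$ for suitable sets $A_m$ of positive measure. Note
that a bounded, disjointly supported sequence in $L^\infty(\mu)$ is
weakly null, since it is the image of the basis of $c_0$ under a bounded
operator.

{\bf Case 1.} There is an atom $A$. Put $A_m=A$. The orbit of $1_A$
consists of indicator functions of atoms, up to sign. Every sequence in
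it has a constant or a disjointly supported subsequence, so it is weakly
precompact.

{\bf Case 2.} There are no atoms. Choose sets $B_m$ of positive measure
inductively, so small that for each $j<m$ the finite union
$$B_{j,m}=\bigcup_{\e\in\Omega}g_j(\e)^{-1}g_m(\e)B_m$$
has measure $<2^{-m}\mu(B_j)$. Then $A_j=B_j-\bigcup_{m>j}B_{j,m}$ has
positive measure. For every $\e$ the sets $g_m(\e)A_m$ are pairwise
disjoint, so $g_m(\e)\lambda_m\to0$ weakly.
\end{proof}

We pass from $F$ to $\G$ by the route taken in \cite{BBF2,FPS}. It rests
on the following two results.
\begin{itemize}
\item An acylindrically hyperbolic group has a maximal finite normal
subgroup $K$, and for every $r\geq 1$ it contains a hyperbolically
embedded subgroup $F_r\times K$, with $F_r$ free of rank $r$
\cite[Theorem 6.14]{DGO}, \cite{Os}.
\item If $H$ is hyperbolically embedded in $\G$, $E$ is a normed
$\G$-module and $n\geq2$, then the restriction
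$EH^n_b(\G;E)\to EH^n_b(H;E)$ is onto \cite[Corollary 1.2]{FPS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{general}]
Choose a hyperbolically embedded subgroup $F\times K$ with $F$ free of
rank 3. Consider the maps
$$EH^n_b(\G;E)\to EH^n_b(\G;E^K)\to EH^n_b(F\times K;E^K)\to
H^n_b(F;E^K),$$
none of which increases the seminorm. The first is induced by averaging
over $K$. This is a $\G$-equivariant projection onto $E^K$, so the first
map is onto. The second is onto by the result just quoted. Since
$H^n(F;E^K)=0$, every class in $H^n_b(F;E^K)$ is exact, and pulling back
by $F\times K\to F$ shows that the third map is onto.

By Theorem \ref{free} it suffices to show that $E^K$ is an admissible
$F$-module. In case (1), the restriction of $\lambda$ to $E^K$ is nonzero
and has weakly precompact orbit, because bounded operators preserve weak
precompactness. Normalize it to have norm 1, choose $v\in E^K$ with
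$\langle\lambda,v\rangle=1$, and take the constant sequences
$\lambda_m=\lambda$ and $v_m=v$. In case (2) we may assume, after a change
of density, that $\mu$ is a probability measure. A nonzero range of a
contractive projection on $L^1(\mu)$, such as $E^K$, is isometric to the
$L^1$ space of a probability measure \cite{Do}. So Lemma \ref{L1}
applies.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $E=V^*$ and take $0\neq\lambda\in V^K\subset E^*$. The orbit of
$\lambda$ is a bounded subset of $V$, so it is weakly precompact by
Rosenthal's theorem. If $v\in E$ satisfies $\langle\lambda,v\rangle=1$,
then so does the average of $v$ over $K$. Hence (1) of Theorem
\ref{general} holds.
\end{proof}

\section{Modules with vanishing cohomology}\label{s:vanishing}

The construction below is an equivariant variant of the pushouts used by
Bourgain and Pisier \cite{BP}, which go back to Kislyakov.

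\begin{proof}[Proof of Theorem \ref{vanishing}]
A separable Banach space that contains $\ell^1$ has a quotient isomorphic
to $C[0,1]$ \cite{Pe}. So we may assume $B=C[0,1]$. Let
$P=\ell^1(\G;B)$, with $\G$ acting by translation, and write its elements
as $\sum_gg\otimes b_g$. Since $P$ is separable, the Banach-Mazur theorem
gives a linear isometric embedding $j:P\to B$. We may assume that
$Y=j(P)$ is a proper subspace, as $B$ is isometric to a proper subspace
of itself. Then $Q=\ell^1(\G;Y)$ is a proper closed submodule of $P$.
Define equivariant operators $U,A:Q\to P$ by
$$U\Big(\sum_gg\otimes y_g\Big)=\frac13\sum_gg\cdot j^{-1}(y_g),
\qquad Aq=q-Uq.$$
We have $\|U\|\leq\frac13$. So $\|Aq\|\geq\frac23\|q\|$, and $A$ is
injective with closed image. Let $V=P/A(Q)$.

The distance from $Aq$ to $Q$ is at most $\|Uq\|\leq\frac12\|Aq\|$. By
Riesz's lemma, $P$ contains a unit vector at distance $>\frac12$ from
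$Q$. Hence $A$ is not onto and $V\neq0$.

For $p\in P$ we have
$$A(1\otimes3j(p))=1\otimes3j(p)-p.$$
So the map $B\to V$ that sends $b$ to the class of $1\otimes b$ is onto.
Therefore $V$ is isomorphic to a quotient of $B$, and $V^*$ is isomorphic
to a subspace of $C[0,1]^*$, which is an $L^1$ space.

Finally, dualizing gives an exact sequence of Banach $\G$-modules
$$0\to V^*\to\ell^\infty(\G;B^*)\to\ell^\infty(\G;Y^*)\to0.$$
By the open mapping theorem it remains exact on bounded inhomogeneous
cochains, so it induces a long exact sequence in bounded cohomology. The
last two modules are relatively injective, and their bounded cohomology
vanishes in positive degrees \cite[Proposition 7.4.1]{Mo}. It follows
that $H^n_b(\G;V^*)=0$ for $n\geq2$.
\end{proof}

\end{document}
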